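\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\OO}{\mathcal{O}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\flux}{flux}

\title[Asymptotic completeness for four bodies]{Final motions in Celestial Mechanics:\\ asymptotic completeness for four bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify, up to a set of measure zero, the final motions of the Newtonian four-body problem in $\R^3$, for arbitrary positive masses. Almost every solution is either Poisson stable or splits, both in the past and in the future, into clusters with distinct asymptotic velocities. In the second case, each cluster of two or more bodies has negative limiting energy and returns infinitely often to a bounded size. Hence escapes at the parabolic rate, or at any slower rate, are improbable. The proof is based on an estimate of the flux of the solutions which reach a large size for the first time. Applications to capture and to the wandering set are given.
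\end{abstract}

\maketitle

\section{Introduction and statement of the main result}\label{sec1}

This paper deals with the long-time behavior of the solutions of the spatial four-body problem
\begin{equation}\label{eq-main}
m_i\ddot x_i=-\sum_{j\ne i}\frac{m_im_j(x_i-x_j)}{|x_i-x_j|^3},\qquad x_i\in\R^3,\quad i=1,\dots,4,
\end{equation}
where $m_1,\dots,m_4>0$. We work in the space
\[
X=\Bigl\{x\in(\R^3)^4\colon \sum_i m_ix_i=0\Bigr\},\qquad \langle x,x'\rangle=\sum_i m_i\,x_i\cdot x_i',
\]
where \eqref{eq-main} reads $\ddot x=\nabla U(x)$, with $U(x)=\sum_{i<j}m_im_j/|x_i-x_j|$. The phase space $\mathcal P$ consists of the pairs $(x,\dot x)\in X\times X$ with $x$ free of collisions. The flow preserves the Lebesgue measure of $\mathcal P$, as well as the energy and the angular momentum
\[
H=\tfrac12|\dot x|^2-U(x),\qquad J=\sum_i m_i\,x_i\wedge\dot x_i .
\]

Much recent work has been devoted to constructing solutions with a prescribed behavior at infinity. Maderna and Venturelli \cite{MV09,MV20} obtained parabolic and hyperbolic motions starting from any configuration. Boscaggin, Dambrosio, Feltrin and Terracini \cite{BDFT} introduced a functional setting which gives parabolic orbits asymptotic to some non-minimal central configurations, also in the presence of time-dependent perturbations. Polimeni and Terracini \cite{PT} then treated all types of expansive motions in a unified way. Our starting point is the remark, made in \cite{BDFT}, that parabolic orbits are intrinsically unstable. We ask whether this is true of \emph{every} way of reaching infinity at a sublinear rate and, more generally, which final motions occur with positive probability.

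For three bodies, the answer comes from Chazy's classification \cite{Ch}; see also \cite{Al}. Up to a null set, a solution is hyperbolic, hyperbolic-elliptic, bounded or oscillatory. The reason is that a sublinear escape of three bodies is rigid: it is either completely parabolic or parabolic-elliptic, and these motions lie on sets of positive codimension.

For four bodies, Saari \cite{Sa73,Sa77} proved that almost every solution is defined for all times. Knauf \cite{Kn} then proved that the asymptotic velocities
\[
a^{\pm}=\lim_{t\to\pm\infty}\frac{x(t)}{t}\in X
\]
exist almost everywhere. In each time direction, the bodies are therefore grouped into \emph{clusters}: two bodies are in the same cluster when they have the same asymptotic velocity. As pointed out in \cite{Kn}, this falls short of \emph{asymptotic completeness}, since it says nothing about the interior of the clusters. In general, one only knows that their size is $\OO(|t|^{2/3})$, by a theorem of Marchal and Saari \cite{MS}. Complete scattering theories are available for forces of finite range \cite{Hu} and for the region where all the clusters are single bodies \cite{FKM}; for the manifold structure of hyperbolic-parabolic motions, see \cite{Sa84}.

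The new difficulty is that a sublinear escape of four bodies is not rigid. Two bodies moving far from a binary can exchange angular momentum with each other, and can take energy from the binary each time one of them passes near it. The conservation laws allow such a system to expand forever, irregularly and as slowly as one likes, without approaching any central configuration. No description of these motions by invariant manifolds is known.

We prove that they form a null set, and that almost surely every cluster is bound. Recall that a solution is \emph{Poisson stable} if $(x(t),\dot x(t))$ accumulates at its initial value both as $t\to+\infty$ and as $t\to-\infty$. The \emph{internal energy} of a cluster is its energy in the frame of its own center of mass, the other bodies being ignored. Here is our main result.

\begin{theorem}\label{th-main}
Let $m_1,\dots,m_4>0$. For almost every initial condition in $\mathcal P$, the solution of \eqref{eq-main} is defined on $\R$, the limits $a^\pm$ exist, and exactly one of the following holds.
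\begin{itemize}
\item[(R)] $a^+=a^-=0$, the energy is negative, and the solution is Poisson stable.
\item[(S)] $a^+\neq0$ and $a^-\ne0$. In each time direction, every cluster of two or more bodies has an internal energy which converges to a strictly negative limit, and a diameter whose lower limit is finite.
\end{itemize}
\end{theorem}

This is the sense in which we use the words asymptotic completeness. The core of Theorem~\ref{th-main} is the following statement, whose proof is independent of \cite{Kn,MS,Sa77}.

\begin{theorem}\label{th-slow}
The initial conditions of the solutions $x\colon[0,+\infty[\,\to X$ of \eqref{eq-main} such that
\begin{equation}\label{eq-slow}
\lim_{t\to+\infty}|x(t)|=+\infty\qquad\text{and}\qquad\liminf_{t\to+\infty}\frac{|x(t)|}{t}=0
\end{equation}
form a set of measure zero.
\end{theorem}

No rate of escape, limit shape or fixed grouping of the bodies is assumed in \eqref{eq-slow}.

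Let us describe the idea. As in the method of Poincar\'e surfaces of Fleischer and Knauf \cite{FK}, we bound the measure of a set of escaping solutions by its flux through a hypersurface, which here consists of the configurations of size $R$. In the study of singular and superhyperbolic motions, the relevant flux is small because close encounters are unlikely. In our case no close encounter need occur, and the conservation laws, even combined with sharp bounds on the velocities, only show that the flux stays \emph{bounded} as $R\to+\infty$. The missing gain comes from counting each solution only at the \emph{first} time it reaches size $R$. After rescaling, these states converge to states of the three-body problem with zero angular momentum which are expanding and have never been larger in the past. Such states form a null set, by the classical argument which excludes permanent capture.

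Two questions are left open. First, a bound cluster may be bounded or oscillatory, and we do not decide whether oscillatory motions have measure zero. This is Kolmogorov's conjecture, which is open already for three bodies (see \cite{Al,GK}). Second, the method stops at four bodies, for the reason given in Remark~\ref{rem-five}. For general $N$, even almost sure global existence is an open problem \cite{Qu}.

\medskip

The paper is organized as follows. Section~\ref{sec2} collects the known results that we use, together with a lemma on the three-body problem. In Section~\ref{sec3} we introduce the norm by which the size of a configuration is measured. Section~\ref{sec4} reduces Theorem~\ref{th-slow} to a flux estimate. Both theorems are proved in Section~\ref{sec5}, and some consequences are drawn in Section~\ref{sec6}.

\medskip

Concerning notation, $|\cdot|$ is the Euclidean norm in $\R^3$ and the mass norm in $X$, $\vol$ is the Lebesgue measure and $\phi_t$ is the flow. The letters $C,c$ denote positive constants which may change from line to line. They depend on the masses and on the parameter $K$ introduced below, but never on $R$ or on $t$.

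\section{Preliminaries on recurrence and flux}\label{sec2}

We will often use the Lagrange--Jacobi identity
\begin{equation}\label{LJ}
\frac{\mathrm d^2}{\mathrm dt^2}|x|^2=4H+2U(x).
\end{equation}
The following three results are needed only to pass from Theorem~\ref{th-slow} to Theorem~\ref{th-main}.
\begin{itemize}
\item[(P1)] (Saari \cite{Sa73,Sa77}, Knauf \cite{Kn}.) Almost every solution of \eqref{eq-main} is defined on $\R$ and has asymptotic velocities $a^\pm\in X$.
\item[(P2)] (Marchal--Saari \cite{MS}.) If a solution is defined for all $t\geq0$ and $x(t)/t\to a\in X$, then $x(t)=at+\OO(t^{2/3})$ as $t\to+\infty$.
\item[(P3)] (Hopf \cite{Ho}.) Almost every solution defined on $\R$ either is Poisson stable or eventually leaves every compact subset of $\mathcal P$ in both time directions.
\end{itemize}

Consider now a smooth, possibly incomplete, flow $\phi_t$ preserving a smooth measure $\mu$, and a smooth hypersurface $S$. The \emph{flux} is the nonnegative measure on $S$ obtained by contracting $\mu$ with the vector field. The map $(p,s)\mapsto\phi_{-s}(p)$ pulls $\mu$ back to $\flux\otimes\,\mathrm ds$. Hence, by the area formula, for all Borel sets $B\subseteq S$ and $D$,
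\begin{equation}\label{area}
\int_B\operatorname{length}\{s>0\colon\phi_{-s}(p)\in D\}\dd\!\flux(p)=\int_D\#\{s>0\colon\phi_s(q)\in B\}\dd\mu(q).
\end{equation}

We apply this formula to the \emph{planar three-body problem} with arbitrary positive masses. Let $\xi=(y,\zeta)\in\R^2\times\R^2$ be orthonormal Jacobi coordinates, and let $U_0$ and $H_0$ be the potential and the energy. The collisionless states with zero angular momentum form a smooth invariant manifold $\mathcal Z$ of dimension $7$. For given $\xi$, the admissible velocities form a three-dimensional space $\Pi_\xi$. The Liouville measure induces on $\mathcal Z$ the invariant measure
\[
\mathrm d\mu=|\xi|^{-1}\dd\xi\dd v,\qquad v\in\Pi_\xi .
\]

\begin{lemma}\label{lem-record}
Let $S=\{|y|=1,\ y\cdot\dot y>0\}\subset\mathcal Z$ and $K>0$. Let $E$ be the set of the states in $S$ whose solution satisfies $|y|\leq1$ and $|\xi|\leq K$ at all negative times at which it is defined. Then $E$ has measure zero in $S$.
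\end{lemma}

\begin{proof}
The set $E$ is closed in $S$, and the flux has positive density on $S$. Since $K$ is arbitrary, it is enough to show that $\flux(E\cap\mathcal N)=0$, where
\[
\mathcal N=\{|\xi|\leq K,\ |H_0|\leq K\}\subset\mathcal Z .
\]
For given $\xi$, the velocities allowed in $\mathcal N$ fill a spherical shell of $\Pi_\xi$. Its volume and its outer radius are both at most $C(1+U_0)^{1/2}$. Moreover, $U_0$ is homogeneous of degree $-1$ and is integrable on the unit sphere of $\R^4$. It follows that
\begin{equation}\label{N-finite}
\mu(\mathcal N)<+\infty,\qquad
\flux\bigl(\mathcal N\cap\{|\xi|=\delta\}\bigr)\leq\frac C\delta\int_{|\xi|=\delta}(1+U_0)\leq C\delta\quad(0<\delta<1).
\end{equation}

We first check that the singular solutions form a $\mu$-null subset of $\mathcal N$. By reversibility, it suffices to consider positive times. By Painlev\'e's theorem (see \cite{SM}), every singularity of the three-body problem is a binary or a triple collision.

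Consider the states of $\mathcal N$ with $|\xi|>\delta_0$ which reach triple collision before time $\tau$. They cross $\mathcal N\cap\{|\xi|=\delta\}$ for every $\delta<\delta_0$. By \eqref{area} and \eqref{N-finite} their measure is at most $C\tau\delta$, and hence is zero.

By the Levi-Civita regularization \cite{LC}, a state leading to a binary collision is a smooth function of the time to collision, the energy, the direction of the collision, and the position and velocity of the third body at the collision. On $\mathcal Z$, the last two vectors are parallel. Thus these states depend smoothly on $1+1+1+3=6$ parameters, and form a null subset of $\mathcal Z$.

Next, an orbit meets $E$ at most once. Indeed, $|y|>1$ immediately after a visit to $S$, and this excludes a later visit to $E$. Also, the backward orbit of a point $p\in E\cap\mathcal N$ stays in $\mathcal N$ during its whole time of existence $T(p)\in\,]0,+\infty]$. Hence \eqref{area} gives
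\[
\int_{E\cap\mathcal N}T(p)\dd\!\flux(p)\leq\mu(\mathcal N)<+\infty,
\]
so that $T<+\infty$ almost everywhere on $E\cap\mathcal N$. Applying \eqref{area} once more, with $D$ the null set of the states of $\mathcal N$ which are singular in the past, we find that the same integral vanishes. Since $T>0$, the lemma follows.
\end{proof}

We end this section with two volume bounds for the Kepler problem in $\R^3$, with energy $h(z,\dot z)=|\dot z|^2/2-k/|z|$ and $k>0$. For $z\neq0$, set $\rho=|z|$, $\theta=z/\rho$, $u=\theta\cdot\dot z$ and $L=z\wedge\dot z\in\theta^\perp$. Then
\begin{equation}\label{polar}
\dot z=u\theta+\rho^{-1}L\wedge\theta,\qquad \mathrm dz\dd\dot z=\mathrm d\rho\dd u\dd\theta\dd L,
\end{equation}
where $\mathrm d\theta$ and $\mathrm dL$ are the area elements of $\mathbb S^2$ and of $\theta^\perp$.

\begin{lemma}\label{lem-kepler}
For every $e>0$, the set $\{h\leq-e\}$ has finite volume, and on it $|z|\leq k/e$ and $|z\wedge\dot z|^2\leq2k^2/e$. Moreover, if $r>0$ and $er\leq k/4$, then
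\begin{equation}\label{kepler-vol}
\vol\{|z|\leq r,\ |h|\leq e,\ |z\wedge\dot z|\leq K\}\leq Ce\,r^{3/2}.
\end{equation}
\end{lemma}

\begin{proof}
If $h\leq-e$, then $|z|\leq k/e$ and $|\dot z|^2\leq 2k/|z|$, which gives the first part.

For \eqref{kepler-vol}, fix $\theta$ and $L\neq0$. The area of the section in the $(\rho,u)$-plane is the integral, over $h\in[-e,e]$, of the duration of one passage of the radial motion through $\{\rho\leq r\}$. During this passage $(\rho^2)''=4h+2k/\rho\geq k/r$, so the duration is at most $Cr^{3/2}$. It remains to integrate over $\theta\in\mathbb S^2$ and $|L|\leq K$.
\end{proof}

\section{The norm $G$}\label{sec3}

The norm $|x|$ feels the internal oscillations of a binary. We replace it by one which only sees the centers of mass of two well separated groups. Convex functions with this property are a standard tool in scattering theory \cite{Gr,De,Ya}, and the argument of Lemma~\ref{lem-escape} below goes back to \cite{MS}.

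A \emph{splitting} is a partition $A$ of $\{1,2,3,4\}$ into two nonempty blocks. Let $X_A\subset X$ be the space of the configurations in which all the bodies of the same block coincide. The orthogonal projection $P_A$ onto $X_A$ moves each body to the center of mass of its block. We set
\[
G(x)=\max_A|P_Ax|,
\]
and call $A$ \emph{optimal} for $x$ if it attains the maximum. Since the spaces $X_A$ span $X$, the function $G$ is a norm, and $G(x)\leq|x|\leq C\,G(x)$.

The proof of the next lemma is the transfer step of Hartigan's clustering algorithm \cite{Ha}.

\begin{lemma}\label{lem-gap}
If $A$ is optimal for $x$, and $i,j$ belong to different blocks of $A$, then $|x_i-x_j|\geq c\,G(x)$.
\end{lemma}

\begin{proof}
By homogeneity and compactness, it suffices to exclude $x_i=x_j$ when $G(x)=1$. Let $A_1\ni i$ and $A_2\ni j$ be the blocks, and let $p_1\ne p_2$ be their centers of mass. Optimality means that
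\[
|x|^2-|P_Ax|^2=\sum_{l\in A_1}m_l|x_l-p_1|^2+\sum_{l\in A_2}m_l|x_l-p_2|^2
\]
is the least value of the right-hand side over all splittings and all $p_1,p_2\in\R^3$.

Suppose that $x_i=x_j$. Up to exchanging the blocks, $|x_i-p_1|\geq|x_i-p_2|$. Then $x_i\neq p_1$, so $A_1\ne\{i\}$. Moving $i$ to $A_2$ does not increase the sum. Replacing $p_1$ by the center of mass of $A_1\setminus\{i\}$, which differs from $p_1$, then decreases it strictly. This is a contradiction.
\end{proof}

Along a solution we write $g(t)=G(x(t))$. This function is locally Lipschitz and has a right derivative $\dot g_+$ at every time.

\begin{lemma}\label{lem-escape}
There exists $C_0>0$ with the following property. If
\begin{equation}\label{escape}
u_0:=\dot g_+(t_0)>2\sqrt{C_0/g(t_0)},
\end{equation}
then $\dot g_+(t)\geq u_0/2$ at all times $t\geq t_0$ at which the solution is defined.
\end{lemma}

\begin{proof}
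Let $A$ be optimal for $x(t)$. Only the forces between different blocks contribute to $P_A\nabla U$. So, by Lemma~\ref{lem-gap}, for a suitable $C_0$ we have at the time $t$
\[
\frac{\mathrm d^2}{\mathrm dt^2}|P_Ax|\geq-|P_A\nabla U(x)|>-\frac{C_0}{g^2}.
\]
Let $F$ satisfy $\ddot F=C_0/g^2$. Then $g+F$ is touched from below, at every point, by a $\mathcal C^2$ function with positive second derivative. Hence $g+F$ is convex, and
\[
\dot g_+(t)\geq u_0-C_0\int_{t_0}^t\frac{\mathrm ds}{g(s)^2},\qquad t\geq t_0 .
\]
If $\dot g_+\geq u_0/2$ on $[t_0,t[$, then $g(s)\geq g(t_0)+u_0(s-t_0)/2$ there, so the term subtracted is at most $2C_0/(u_0g(t_0))<u_0/2$. The conclusion follows by continuation.
\end{proof}

As a consequence, a solution on $[0,+\infty[$ with $\liminf_{t\to+\infty}|x(t)|/t=0$ obeys the \emph{speed limit}
\begin{equation}\label{limit1}
\dot g_+(t)\leq2\sqrt{C_0/g(t)},\qquad\text{for every }t\geq0 .
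\end{equation}
By integration,
\begin{equation}\label{limit2}
g(t_2)^{3/2}\leq g(t_1)^{3/2}+3\sqrt{C_0}\,(t_2-t_1),\qquad 0\leq t_1\leq t_2 .
\end{equation}

\section{The general strategy}\label{sec4}

By \eqref{LJ}, a solution satisfying \eqref{eq-slow} has $H\leq0$, and $\{H=0\}$ is a null set. Given positive integers $K$ and $\tau$, let $D$ be the Borel set of the initial conditions of the solutions satisfying \eqref{eq-slow} and
\begin{equation}\label{def-D}
-K\leq H\leq-\frac1K,\qquad|J|\leq K,\qquad g(0)\leq K,\qquad g(t)>K\ \text{ for every }t\geq\tau .
\end{equation}
To prove Theorem~\ref{th-slow}, it is enough to show that $\vol(D)=0$ for every $K$ and $\tau$. These two numbers are fixed until the end of Section~\ref{sec5.2}.

\subsection{Changing variables}\label{sec4.1}

A \emph{flag} is a splitting $A$ together with a pair $\{i,j\}$ contained in one of its blocks. It determines Jacobi coordinates $(y,\zeta,z)\in(\R^3)^3$ on $X$, as follows:
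\begin{itemize}
\item $y$ is proportional to the difference of the centers of mass of the two blocks;
\item $z$ is proportional to $x_i-x_j$;
\item if a block has three bodies, $\zeta$ is proportional to the vector from the center of mass of $\{i,j\}$ to the third one; otherwise it is proportional to the relative position of the other pair.
\end{itemize}
The factors are chosen so that
\[
|x|^2=|y|^2+|\zeta|^2+|z|^2,\qquad|P_Ax|=|y|,\qquad J=y\wedge\dot y+\zeta\wedge\dot\zeta+z\wedge\dot z .
\]

The vector $\xi=(y,\zeta)$ describes the three-body configuration obtained by merging $i$ and $j$ at their center of mass. Let $U_0(\xi)$ be its Newtonian potential and $d(\xi)$ its least mutual distance. Then, for a constant $k>0$,
\begin{equation}\label{def-W}
U=\frac k{|z|}+U_0(\xi)+W(\xi,z),\qquad |W|+d\,|\nabla_\xi W|\leq C\frac{|z|^2}{d^3}\quad\text{if }|z|\leq c\,d .
\end{equation}
Thus $\ddot\xi=\nabla U_0(\xi)+\nabla_\xi W(\xi,z(t))$ is a lower order, time-dependent perturbation of a homogeneous problem, of the kind studied in \cite{BDFT}. We denote by $h=|\dot z|^2/2-k/|z|$ the energy of the pair, and we set
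\[
\mathcal K=\{(z,\dot z)\colon h\leq-1/(2K)\}.
\]
By Lemma~\ref{lem-kepler}, $\mathcal K$ has finite volume and $z\wedge\dot z$ is bounded on it.

\begin{lemma}\label{lem-pair}
There exist $b,d_0>0$ such that the following holds for every flag and every solution with $H\leq-1/K$.
\begin{itemize}
\item[(i)] If $\{i,j\}$ is a closest pair at some time, then $|z|\leq b$ at that time.
\item[(ii)] If $d(\xi)\geq d_0$ on a time interval and $|z|\leq b$ at one of its points, then $|z|\leq b$ and $(z,\dot z)\in\mathcal K$ on the whole interval.
\end{itemize}
\end{lemma}

\begin{proof}
Since $U\geq1/K$, statement (i) holds for $b$ large. We also require $b\geq2Kk$ for every flag. If $|z|\leq2b$ and $d\geq d_0$, with $d_0$ large, then
\[
h=H-\tfrac12|\dot\xi|^2+U_0+W\leq-\frac1K+\frac C{d_0}\leq-\frac1{2K},
\]
and therefore $|z|\leq2Kk\leq b$. Statement (ii) follows by continuity.
\end{proof}

\subsection{A first-passage argument}\label{sec4.2}

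Let $R$ be large. For a solution starting in $D$, let $t_R>0$ be the first time at which $g=R$. By Lemmas~\ref{lem-gap} and~\ref{lem-pair}(i), at this time a closest pair is contained in a block of every optimal splitting.

Given a flag, let $B_R$ be the set of the states $(x(t_R),\dot x(t_R))$, of solutions starting in $D$, for which $A$ is optimal and $\{i,j\}$ is a closest pair. It lies in the hypersurface $\{|y|=R\}$. By $\flux(B_R)$ we mean the outer measure of $B_R$.

By \eqref{def-D}, the times at which a given orbit lies in $D$ differ by at most $\tau$. Every orbit starting in $D$ meets $B_R$ for at least one flag. So \eqref{area} gives
\[
\vol(D)\leq\tau\sum_{\text{flags}}\flux(B_R),
\]
and Theorem~\ref{th-slow} is a consequence of the following proposition.

\begin{proposition}\label{prop-flux}
For every flag, $\flux(B_R)\to0$ as $R\to+\infty$.
\end{proposition}

On $\{|y|=R\}$ we write $y=R\theta$ and $\dot y=u\theta+R^{-1}L\wedge\theta$, with $L=y\wedge\dot y$. By \eqref{polar},
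\begin{equation}\label{flux-form}
\mathrm d\!\flux=|u|\dd u\dd\theta\dd L\dd\zeta\dd\dot\zeta\dd z\dd\dot z .
\end{equation}
We have $|y(t)|\leq g(t)$, with equality at $t_R$, and $g\leq R$ on $[0,t_R]$. Hence $0\leq u\leq\dot g_+(t_R)$. Recalling \eqref{limit1}, we obtain
\begin{equation}\label{basic}
0\leq u\leq CR^{-1/2},\qquad|\zeta|\leq CR,\qquad|z|\leq b\qquad\text{on }B_R .
\end{equation}

\section{Proof of Theorem~\ref{th-main}}\label{sec5}

Proposition~\ref{prop-flux} is proved in Sections~\ref{sec5.1} and~\ref{sec5.2}, where the flag is fixed. Section~\ref{sec5.3} deals with the solutions having more than one cluster, and Section~\ref{sec5.4} puts the pieces together.

\subsection{Preliminary estimates}\label{sec5.1}

The speed limit controls only the radial part of $\dot y$. We show that it also forces the middle Jacobi vector to move at most at a parabolic speed.

\begin{lemma}\label{lem-speed}
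There exist $\rho_0,\Lambda>0$ such that, for $R$ large, every state of $B_R$ with $|\zeta|\geq\rho_0$ satisfies
\begin{equation}\label{speed}
(z,\dot z)\in\mathcal K,\qquad|L+\zeta\wedge\dot\zeta|\leq C,\qquad|\dot\zeta|^2\leq\frac{\Lambda}{|\zeta|}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\gamma(\xi)$ be the least distance between two of the three merged bodies which lie in different blocks. The function $\gamma$ is Lipschitz, and $d(\xi)=\min\{\gamma(\xi),c_1|\zeta|\}$ for a constant $c_1>0$. By Lemma~\ref{lem-gap} and the bound $|z|\leq b$, we have $\gamma\geq c_2R$ on $B_R$.

Set $\rho_0=2d_0/c_1$. Then the first assertion in \eqref{speed} follows from Lemma~\ref{lem-pair}. The second follows from the first, since $|J|\leq K$.

To prove the third, put $\rho=|\zeta(t_R)|$ and $V=|\dot\zeta(t_R)|$, and suppose that $\rho V^2>\Lambda$. We will choose a small $\varepsilon>0$, and then take $\Lambda\geq1$ and $R$ large in terms of $\varepsilon$. The constants $C,c,c_3,\ell$ below do not depend on $\varepsilon$ or $\Lambda$. From \eqref{basic} we get
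\begin{equation}\label{V-large}
V\geq c\sqrt{\Lambda/R},\qquad|\dot\xi(t_R)|\leq V+u+\frac{C+\rho V}{R}\leq CV .
\end{equation}

Use the time $s=\pm(t-t_R)$, choosing the sign so that $\zeta\cdot\zeta'\geq0$ at $s=0$, where the prime denotes $\mathrm d/\mathrm ds$. The free motion $\xi^0(s)=\xi(0)+s\,\xi'(0)$ satisfies, for $s\geq0$,
\begin{equation}\label{free}
|\zeta^0(s)|^2\geq\rho^2+V^2s^2,\qquad|\xi^0(s)|^2\geq R^2-2Rus+V^2s^2 .
\end{equation}
Fix $\ell$ such that $|x|\geq\ell R/2$ implies $G(x)\geq2R$, and let
\[
s_0=\ell R/V\leq C\Lambda^{-1/2}R^{3/2}.
\]
By \eqref{limit2}, $t_R\geq cR^{3/2}$. So, for $\Lambda$ large, the interval $0\leq s\leq s_0$ corresponds to positive times $t$. If it lies before $t_R$, then $g\leq R$ on it. If it lies after $t_R$, we apply \eqref{limit2}. In both cases,
\begin{equation}\label{g-small}
g\leq(1+C\Lambda^{-1/2})R\qquad\text{for }0\leq s\leq s_0 .
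\end{equation}

Let $[0,s_1]\subseteq[0,s_0]$ be the largest interval on which
\[
\gamma(\xi(s))\geq\varepsilon R\qquad\text{and}\qquad|\xi'(s)-\xi'(0)|\leq\varepsilon V .
\]
On this interval $|\xi-\xi^0|\leq\varepsilon Vs$, so that $|\zeta|\geq(\rho+Vs)/2$ by \eqref{free}. Hence $d\geq d_0$ and, by Lemma~\ref{lem-pair}, $|z|\leq b$. By \eqref{def-W} we have $|\xi''|\leq C/d^2$, and therefore
\[
|\xi'(s)-\xi'(0)|\leq C\int_0^{s_1}\Bigl(\frac1{(\rho+Vs)^2}+\frac1{\varepsilon^2R^2}\Bigr)\dd s\leq\frac{C}{\varepsilon^2\rho V}\leq\frac{CV}{\varepsilon^2\Lambda}<\varepsilon V
\]
for $\Lambda$ large. Thus either $s_1=s_0$ or $\gamma(\xi(s_1))=\varepsilon R$.

If $s_1=s_0$, then $|x|\geq|\zeta|\geq\ell R/2$ at $s_1$. So $g\geq2R$, against \eqref{g-small}.

Suppose that $\gamma(\xi(s_1))=\varepsilon R$, with $\varepsilon\leq c_2/2$. By \eqref{V-large}, $\gamma$ varies at a rate at most $CV$, so $Vs_1\geq c_3R$. Moreover, $us_1\leq C\Lambda^{-1/2}R\leq\varepsilon R$. By \eqref{free},
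\[
|x(s_1)|\geq|\xi(s_1)|\geq R\sqrt{1+c_3^2-2\varepsilon}-\varepsilon\ell R .
\]
At $s_1$, two of the three merged bodies are at distance $\varepsilon R$, and $|z|\leq b\leq\varepsilon R$. So $x(s_1)$ lies within distance $C\varepsilon R$ of $X_{A'}$, for some splitting $A'$. It follows that
\[
G(x(s_1))\geq|P_{A'}x(s_1)|\geq R\Bigl(\sqrt{1+c_3^2-2\varepsilon}-C\varepsilon\Bigr).
\]
For $\varepsilon$ small the last factor is larger than $1$. This contradicts \eqref{g-small} when $\Lambda$ is large.
\end{proof}

The states not covered by Lemma~\ref{lem-speed} carry little flux.

\begin{lemma}\label{lem-compact}
For $R$ large, $\flux(B_R\cap\{|\zeta|\leq\rho_0\})\leq C/R$.
\end{lemma}

\begin{proof}
Let $\perp$ denote the component orthogonal to $\theta$. In \eqref{flux-form}, replace the variable $L$ by
\[
J^\perp=L+(\zeta\wedge\dot\zeta+z\wedge\dot z)^\perp .
\]
This change of variables has Jacobian $1$, and $|J^\perp|\leq K$ on $B_R$. Fix $u,\theta,J^\perp,\zeta,z$. As a function of $v=(\dot\zeta,\dot z)\in\R^6$, the kinetic energy is
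\[
Q(v)=\frac{u^2}2+\frac{|J^\perp-(\zeta\wedge\dot\zeta+z\wedge\dot z)^\perp|^2}{2R^2}+\frac{|v|^2}2 .
\]
This is a nonnegative quadratic polynomial whose Hessian is at least the identity. So $\vol\{Q\leq\lambda\}=\omega\,(\lambda-\min Q)_+^3$, where $\omega$ is bounded by an absolute constant. By \eqref{def-D} we have $U-K\leq Q\leq U$, which confines $v$ to a set of volume at most $CU^2$.

Since $|\cdot|^{-2}$ is locally integrable in $\R^3$, the integral of $U^2$ over $\{|\zeta|\leq\rho_0,\ |z|\leq b\}$ is bounded, uniformly in $\theta$ and in $R$ large. Finally, $\int u\dd u\leq C/R$ by \eqref{basic}.
\end{proof}

\subsection{The blow-down argument}\label{sec5.2}

It remains to estimate the flux of $B_R'=B_R\cap\{|\zeta|\geq\rho_0\}$. We introduce the rescaled variables
\[
\hat u=R^{1/2}u,\qquad\hat\zeta=R^{-1}\zeta,\qquad\hat v=R^{1/2}\dot\zeta,\qquad M=\hat\zeta\wedge\hat v .
\]
Since $L\perp\theta$, the second condition in \eqref{speed} gives
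\begin{equation}\label{band}
|R^{-1/2}L+M|\leq CR^{-1/2},\qquad|\theta\cdot M|\leq CR^{-1/2}\qquad\text{on }B_R' .
\end{equation}

Consider the eight-dimensional manifold
\[
\mathcal Q=\bigl\{(\hat\theta,\hat u,\hat\zeta,\hat v)\in\mathbb S^2\times\R\times\R^3\times\R^3\colon M\ne0,\ \hat\theta\cdot M=0\bigr\},
\]
endowed with the measure
\[
\mathrm d\nu=|M|^{-1}\dd\hat\theta\dd\hat u\dd\hat\zeta\dd\hat v,
\]
where $\mathrm d\hat\theta$ is the arc length on the unit circle of $M^\perp$. We identify a point of $\mathcal Q$ with the state
\begin{equation}\label{limit-state}
y=\hat\theta,\qquad\dot y=\hat u\hat\theta-M\wedge\hat\theta,\qquad\zeta=\hat\zeta,\qquad\dot\zeta=\hat v
\end{equation}
of the three-body problem $\ddot\xi=\nabla U_0(\xi)$. This state lies in the plane $M^\perp$ and has zero angular momentum.

We discard from $B_R'$ the states with $\theta\wedge M=0$, which have zero flux. We then define a map $\pi_R\colon B_R'\to\mathcal Q$, by taking as $\hat\theta$ the normalized orthogonal projection of $\theta$ onto $M^\perp$.

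\begin{lemma}\label{lem-nu}
For $R$ large, the sets $\pi_R(B_R')$ are contained in a fixed closed set $\mathcal Q_0\subset\mathcal Q\cap\{\hat u\geq0\}$ with $\nu(\mathcal Q_0)<+\infty$. Moreover,
\begin{equation}\label{push}
\flux\bigl(\pi_R^{-1}(F)\bigr)\leq C\,\nu(F),\qquad\text{for every Borel set }F\subseteq\mathcal Q .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{basic} and \eqref{speed}, we can take
\[
\mathcal Q_0=\{0\leq\hat u\leq C,\ |\hat\zeta|\leq C,\ |\hat\zeta|\,|\hat v|^2\leq\Lambda\}.
\]
We have $\int_{|\hat v|\leq V}|\hat\zeta\wedge\hat v|^{-1}\dd\hat v=CV^2/|\hat\zeta|$. Therefore
\[
\nu(\mathcal Q_0)\leq C\int_{|\hat\zeta|\leq C}|\hat\zeta|^{-2}\dd\hat\zeta<+\infty .
\]

To prove \eqref{push}, we examine the factors in \eqref{flux-form}. By \eqref{speed}, the variables $L,z,\dot z$ range over sets of bounded measure. Next,
\[
u\dd u\leq CR^{-1}\dd\hat u,\qquad\mathrm d\zeta\dd\dot\zeta=R^{3/2}\dd\hat\zeta\dd\hat v .
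\]
Finally, $\mathrm d\theta=\mathrm d\hat\theta\dd\eta$, where $\eta=\theta\cdot M/|M|$. By \eqref{band}, $\eta$ ranges over an interval of length at most $CR^{-1/2}/|M|$. The powers of $R$ cancel, and \eqref{push} follows.
\end{proof}

So far, we know that $\flux(B_R)$ is bounded. We now use the fact that $t_R$ is a first passage to show that it tends to zero.

\begin{proof}[Proof of Proposition~\ref{prop-flux}]
Let $\mathcal Q_1\subset\mathcal Q$ be the open set where $\hat u>0$ and the configuration $(\hat\theta,\hat\zeta)$ has no collisions. Then $\nu(\mathcal Q_0\setminus\mathcal Q_1)=0$. For $n$ large, let $F_n$ be the closure in $\mathcal Q_1$ of
\[
\mathcal Q_1\cap\bigcup_{R\geq n}\pi_R(B_R'),
\]
and let $F=\bigcap_nF_n$. The sets $F_n$ decrease and have finite measure. Hence, by Lemmas~\ref{lem-compact} and~\ref{lem-nu},
\[
\limsup_{R\to+\infty}\flux(B_R)\leq C\lim_{n\to\infty}\nu(F_n)=C\,\nu(F).
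\]
We claim that $\nu(F)=0$.

Let $q\in F$, and let $\xi_*=(y_*,\zeta_*)$ be the solution of the three-body problem with initial state \eqref{limit-state}. There exist $R_n\to+\infty$ and solutions starting in $D$ whose states at their first passage times $t_n=t_{R_n}$ belong to $B'_{R_n}$ and have images under $\pi_{R_n}$ converging to $q$. Let $\xi_n$ be the $\xi$-component of the $n$-th solution, and put
\[
\hat\xi_n(s)=R_n^{-1}\,\xi_n\bigl(t_n+R_n^{3/2}s\bigr),\qquad s\geq s_n:=-t_nR_n^{-3/2}.
\]
By \eqref{band} and the fact that $M\neq0$ at $q$, the states $(\hat\xi_n(0),\hat\xi_n'(0))$ converge to \eqref{limit-state}.

Let $[-T,0]$ be a compact interval on which $\xi_*$ is defined, and choose $\delta>0$ such that $d(\xi_*)\geq2\delta$ on it. As long as $d(\hat\xi_n)\geq\delta$, Lemma~\ref{lem-pair} gives $|z|\leq b$ for $n$ large. Then, by \eqref{def-W},
\[
\hat\xi_n''=\nabla U_0(\hat\xi_n)+\OO(R_n^{-2}).
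\]
By Gronwall's inequality, $\hat\xi_n-\xi_*\to0$ uniformly on $[\max\{-T,s_n\},0]$. On the other hand, $|\hat\xi_n(s_n)|\leq C/R_n$ by \eqref{def-D}, while $\xi_*$ stays away from the origin on $[-T,0]$. Hence $s_n<-T$ for $n$ large. Since $g\leq R_n$ on $[0,t_n]$, we conclude that
\begin{equation}\label{past}
|y_*(s)|\leq1\quad\text{and}\quad|\xi_*(s)|\leq C\qquad\text{at all negative times at which $\xi_*$ is defined.}
\end{equation}

The map $\mathcal Q_1\to\mathbb S^2$ given by $M/|M|$ commutes with rotations, so it is a submersion. Through \eqref{limit-state}, each of its fibers is an open subset of the hypersurface $S$ of Lemma~\ref{lem-record}, for the three-body problem in the corresponding plane. By \eqref{past} and that lemma, $F$ meets each fiber in a null set. By Fubini's theorem, $\nu(F)=0$.
\end{proof}

This completes the proof of Theorem~\ref{th-slow}.

\begin{remark}\label{rem-five}
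Suppose that $n\geq3$ groups of bodies are at mutual distances of order $R$ and move at speeds of order $R^{-1/2}$, with bounded total angular momentum. The count made in Lemma~\ref{lem-nu} then gives a flux of order $R^{3(n-3)/2}$. With four bodies and negative energy we have $n\leq3$, and a gain without any rate is enough. With five bodies, a gain of a power of $R$ would be needed, and our argument does not provide it.
\end{remark}

\subsection{Solutions with several clusters}\label{sec5.3}

In this section we prove the following result.

\begin{proposition}\label{prop-clusters}
For almost every solution on $[0,+\infty[$ such that $x(t)/t\to a\ne0$, each cluster of two or more bodies has an internal energy which converges to a strictly negative limit, and a diameter whose lower limit is finite.
\end{proposition}

The proof uses the conservation of volume at fixed large times. We fix the partition into clusters and write $x=Y+\sigma$, where $Y$ is the orthogonal projection which moves each body to the center of mass of its cluster. We denote by $\sigma_\Gamma$ the component of $\sigma$ in the cluster $\Gamma$, and by $U_\Gamma$, $E_\Gamma$, $J_\Gamma$ the internal potential, energy and angular momentum of $\Gamma$. By (P2),
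\begin{equation}\label{MS}
Y=at+\OO(t^{2/3}),\qquad|\sigma|=\OO(t^{2/3}).
\end{equation}
Let $U_{\rm e}$ be the part of $U$ due to pairs of bodies in different clusters, and let
\[
\Psi(Y,\sigma)=U_{\rm e}(Y+\sigma)-U_{\rm e}(Y).
\]
The term of $\Psi$ which is linear in $\sigma$ vanishes. Hence, for large $t$,
\begin{equation}\label{tidal}
\begin{gathered}
\Psi=\OO(t^{-5/3}),\qquad\nabla_Y\Psi=\OO(t^{-8/3}),\qquad\ddot Y=\nabla U_{\rm e}(Y)+\nabla_Y\Psi,\\
\ddot\sigma_\Gamma=\nabla U_\Gamma(\sigma_\Gamma)+f_\Gamma,\qquad|f_\Gamma|\leq C|\sigma_\Gamma|\,t^{-3}.
\end{gathered}
\end{equation}

In this section the constants, and the times from which the estimates hold, depend at first on the solution. Bounding them by integers splits each set under study into countably many Borel sets of finite measure, on each of which all the estimates are uniform. We let $D$ denote one of these sets.

\begin{lemma}\label{lem-outer}
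For $t$ large and for every Borel set $\mathcal V$ of internal states,
\begin{equation}\label{marginal}
\vol\{p\in D\colon(\sigma(t),\dot\sigma(t))\in\mathcal V\}\leq C\vol(\mathcal V).
\end{equation}
\end{lemma}

\begin{proof}
We use the usual logarithmic correction of long-range scattering (see \cite{De,FKM}). Since $\ddot Y=\OO(t^{-2})$, we have $\dot Y=a+\OO(t^{-1})$ and $Y=at+\OO(\log t)$. By \eqref{tidal} and the homogeneity of $U_{\rm e}$, the function
\[
\beta=Y-t\dot Y+(\log t)\,\nabla U_{\rm e}(\dot Y)
\]
satisfies
\[
\dot\beta=\frac1t\bigl(\nabla U_{\rm e}(\dot Y)-\nabla U_{\rm e}(Y/t)\bigr)+\OO(t^{-5/3})=\OO(t^{-5/3}).
\]
So $\dot Y$ and $\beta$ are bounded. For fixed $t$, the map $(Y,\dot Y)\mapsto(\beta,\dot Y)$ preserves volume. Thus $(Y(t),\dot Y(t))$ lies in a set of volume at most $C$, and \eqref{marginal} follows from Liouville's theorem.
\end{proof}

\begin{lemma}\label{lem-inner}
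For every cluster $\Gamma$ of two or three bodies, $J_\Gamma$ is bounded and $E_\Gamma$ has a finite limit $E^\infty_\Gamma\leq0$. The difference $E_\Gamma-E_\Gamma^\infty$ is $\OO(t^{-4/3})$ for a pair, and $\OO(t^{-5/3})$ for a triple.
\end{lemma}

\begin{proof}
By \eqref{MS} and \eqref{tidal}, $\dot J_\Gamma=\OO(t^{-5/3})$.

For a pair, $|\sigma_\Gamma|^2|\dot\sigma_\Gamma|^2\leq2|E_\Gamma||\sigma_\Gamma|^2+C|\sigma_\Gamma|$. Hence
\[
|\dot E_\Gamma|\leq|f_\Gamma||\dot\sigma_\Gamma|\leq Ct^{-7/3}(1+|E_\Gamma|)^{1/2},
\]
which gives the convergence and its rate.

For a triple, $\sigma=\sigma_\Gamma$, and
\[
\frac{\mathrm d}{\mathrm dt}(E_\Gamma-\Psi)=-\langle\nabla_Y\Psi,\dot Y\rangle=\OO(t^{-8/3}).
\]
Since $\Psi=\OO(t^{-5/3})$, the claim follows in this case too.

Finally,
\begin{equation}\label{LJ2}
\frac{\mathrm d^2}{\mathrm dt^2}|\sigma_\Gamma|^2=4E_\Gamma+2U_\Gamma+\OO(t^{-5/3}),
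\end{equation}
so a positive limit would contradict \eqref{MS}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-clusters}]
A pair with $E_\Gamma^\infty<0$ is bounded. So we have to show that $\vol(D)=0$ in each of the following three cases.

\smallskip
\noindent\emph{Case 1: a pair with $E^\infty_\Gamma=0$.}
Apply \eqref{kepler-vol} with $r=Ct^{2/3}$ and $e=Ct^{-4/3}$. It shows that the internal state of this pair lies, at time $t$, in a set of volume $\OO(t^{-1/3})$. If there is a second pair, its state lies in a set of bounded volume, by one of the two parts of Lemma~\ref{lem-kepler}. Letting $t\to+\infty$ in \eqref{marginal}, we get $\vol(D)=0$.

\smallskip
\noindent\emph{Case 2: a triple with $E^\infty_\Gamma<0$ and $|\sigma|\to+\infty$.}
Since $U_\Gamma\geq|E_\Gamma^\infty|/2$ for large $t$, one of the three mutual distances is bounded, while the other two tend to infinity. By continuity, the closest pair is eventually always the same. Let $(\zeta,z)$ be the corresponding Jacobi coordinates, so that $z$ is bounded and $\rho=|\zeta|\to+\infty$.

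The energy of the pair is at most $E_\Gamma+\OO(1/\rho)\leq E_\Gamma^\infty/2$. By Lemma~\ref{lem-kepler}, $(z,\dot z)$ stays in a set of finite volume and $z\wedge\dot z$ is bounded. Hence $\zeta\wedge\dot\zeta$ is bounded as well. For a constant $k'>0$, we have
\begin{equation}\label{outer-kepler}
\ddot\zeta=-k'\frac{\zeta}{\rho^3}+\OO(\rho^{-4})+\OO(\rho\,t^{-3}).
\end{equation}
As $\rho^3=\OO(t^2)$, this yields $\ddot\rho=-(k'+o(1))\rho^{-2}$. So $\rho$ is eventually concave, and $\dot\rho$ decreases to zero through positive values. Multiplying by $\dot\rho$ and integrating up to $+\infty$, we find $\dot\rho^2\sim2k'/\rho$. Therefore $\rho\geq ct^{2/3}$ and $|\dot\zeta|\leq Ct^{-1/3}$.

The Kepler energy $|\dot\zeta|^2/2-k'/\rho$ thus tends to zero. By \eqref{outer-kepler} its derivative is $\OO(t^{-8/3})$, so it is $\OO(t^{-5/3})$. By \eqref{kepler-vol}, the state $(\zeta,\dot\zeta)$ lies at time $t$ in a set of volume $\OO(t^{-2/3})$. Again, \eqref{marginal} gives $\vol(D)=0$.

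\smallskip
\noindent\emph{Case 3: a triple with $E^\infty_\Gamma=0$.}
Let $r=|\sigma|$. Since $U_\Gamma\geq c/r$, formulas \eqref{MS} and \eqref{LJ2} give $(r^2)''\geq ct^{-2/3}$. Using also the convexity of $r^2$ and the bound $r^2\leq Ct^{4/3}$, we obtain
\begin{equation}\label{r-rate}
ct^{2/3}\leq r\leq Ct^{2/3},\qquad ct^{-1/3}\leq\dot r\leq Ct^{-1/3}.
\end{equation}
Let $w$ be the component of $\dot\sigma$ orthogonal to $\sigma$. A computation which goes back to Sundman gives
\[
\sqrt r\,\frac{\mathrm d}{\mathrm dt}\bigl(\sqrt r\,\dot r\bigr)=\tfrac12|w|^2+E_\Gamma+\langle\sigma,f_\Gamma\rangle=\tfrac12|w|^2+\OO(t^{-5/3}).
\]
By \eqref{r-rate}, $\sqrt r\,\dot r$ is bounded. Hence $\int^{+\infty}t^{2/3}|w|^2\,t^{-1}\dd t\leq C$ on $D$ and, by Fubini's theorem,
\[
\liminf_{t\to+\infty}\int_Dt^{2/3}|w(t)|^2\dd\!\vol=0 .
\]
So, given $\varepsilon>0$, there are arbitrarily large times $t$ at which $|w|\leq\varepsilon t^{-1/3}$ on a subset of $D$ of measure at least $\vol(D)/2$.

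We estimate the volume of the corresponding internal states. Write $\sigma=(\zeta,z)$ in Jacobi coordinates, with $\zeta\wedge z\neq0$. The linear map $w\mapsto J_\Gamma$, defined on the five-dimensional space $\sigma^\perp$, has adjoint $\omega\mapsto(\omega\wedge\zeta,\omega\wedge z)$. The product of its three singular values is therefore the square root of the determinant of the inertia tensor, that is, $r\,|\zeta\wedge z|$. Consequently, the conditions $|J_\Gamma|\leq C$ and $|w|\leq\varepsilon t^{-1/3}$ confine $w$ to a set of volume at most
\[
\frac{C\varepsilon^2t^{-2/3}}{r\,|\zeta\wedge z|}.
\]
For given $\sigma$ and $w$, the conditions $|E_\Gamma|\leq Ct^{-5/3}$ and $\dot r\geq ct^{-1/3}$ confine $\dot r$ to an interval of length at most $Ct^{-4/3}$. Finally, the function $1/(r|\zeta\wedge z|)$ is locally integrable on $\R^6$ and homogeneous of degree $-3$, so its integral over $\{r\leq Ct^{2/3}\}$ is $\OO(t^2)$. By \eqref{marginal},
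\[
\vol(D)\leq C\,\varepsilon^2\,t^{-2/3}\,t^{-4/3}\,t^2=C\varepsilon^2 .
\]
Since $\varepsilon$ is arbitrary, $\vol(D)=0$.
\end{proof}

\subsection{Conclusion of the proof}\label{sec5.4}

By (P1), we may assume that the solution is defined on $\R$ and that $a^\pm$ exist. We also discard the null sets given by (P3), Theorem~\ref{th-slow} and Proposition~\ref{prop-clusters}, together with their images under time reversal.

Suppose that $a^+=0$. By Theorem~\ref{th-slow}, there is a sequence $t_n\to+\infty$ along which $|x(t_n)|$ is bounded. By \eqref{limit2}, $|x|$ is bounded on the intervals $[t_n,t_n+1]$, uniformly in $n$. Let $\chi\geq0$ be a smooth function supported in $]0,1[$, with integral $1$. By \eqref{LJ},
\[
2\int_0^1\chi(s)\,U(x(t_n+s))\dd s=\int_0^1\chi''(s)\,|x(t_n+s)|^2\dd s-4H ,
\]
and the right-hand side is bounded. So there are times $t_n'\in[t_n,t_n+1]$ at which both $|x|$ and $U(x)$ are bounded. By conservation of energy, the states at these times lie in a compact subset of $\mathcal P$.

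By (P3), the solution is Poisson stable, and in particular $a^-=0$. Moreover $H<0$, since otherwise $|x|^2$ would be strictly convex by \eqref{LJ}. Thus (R) holds. The same argument applies if $a^-=0$.

In the remaining case $a^+\ne0$ and $a^-\ne0$, and (S) follows from Proposition~\ref{prop-clusters}, applied in both time directions. Theorem~\ref{th-main} is proved. \qed

\section{Some applications}\label{sec6}

\subsection{Parabolic orbits and Chazy's classification}

In both alternatives of Theorem~\ref{th-main}, the distance between two bodies with the same asymptotic velocity has a finite lower limit. This gives the following statement.

\begin{corollary}\label{cor-distances}
For almost every solution of \eqref{eq-main} and for all $i\ne j$, either $|x_i-x_j|/t$ has a positive limit as $t\to+\infty$, or $\liminf_{t\to+\infty}|x_i-x_j|<+\infty$.
\end{corollary}

Thus the motions in which some mutual distance tends to infinity at a sublinear rate form a null set, whatever the other bodies do. Besides the parabolic and hyperbolic-parabolic motions of \cite{BDFT,MV09,PT}, this set contains, for instance, the parabolic escapes of one body from a bounded or oscillatory triple. Up to a null set, only five types of final motion remain:
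\begin{enumerate}
\item four bodies which separate linearly;
\item a bounded binary and two single bodies, which separate linearly;
\item two bounded binaries which separate linearly;
\item a bounded or oscillatory triple and a single body, which separate linearly;
\item a Poisson stable motion, bounded or oscillatory.
\end{enumerate}

The exceptional set of Theorem~\ref{th-main} is invariant under the scalings $(x,\dot x)\mapsto(\lambda x,\lambda^{-1/2}\dot x)$, $\lambda>0$. Hence, by Fubini's theorem, the classification holds almost everywhere on \emph{each} level of nonzero energy.

\subsection{Scattering and capture}

A solution which comes from infinity is not Poisson stable. Hence Theorem~\ref{th-main} has the following consequence.

\begin{corollary}
Almost every solution of \eqref{eq-main} such that $|x(t)|\to+\infty$ as $t\to-\infty$ is of one of the types {\rm(1)--(4)} in the past, and of one of the types {\rm(1)--(4)} in the future.
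\end{corollary}

For example, almost surely the encounter of two binaries ends with the linear separation of bound fragments. It produces neither a permanent four-body system nor one which slowly dissolves.

\subsection{The wandering set}

A point of $\mathcal P$ is \emph{wandering} if it has a neighborhood to which no solution starting in that neighborhood returns after some fixed time. Let $\mathcal W$ be the open set of the wandering points. Herman \cite{He} asked whether the non-wandering set of the $N$-body problem is nowhere dense. For four bodies, this turns out to be the same as asking whether linear escapes are dense.

\begin{corollary}
Let $\mathcal L$ be the set of the initial conditions of the solutions on $[0,+\infty[$ such that $\liminf_{t\to+\infty}|x(t)|/t>0$. Then $\mathcal L\subseteq\mathcal W$ and $\vol(\mathcal W\setminus\mathcal L)=0$. In particular, $\mathcal L$ and $\mathcal W$ have the same closure.
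\end{corollary}

\begin{proof}
Consider a solution starting in $\mathcal L$. It cannot satisfy \eqref{limit2}, so \eqref{escape} holds at some time $t_0$ at which $g$ is differentiable. At this time, $\frac{\mathrm d}{\mathrm dt}|P_Ax|=\dot g$ for every optimal splitting $A$.

For nearby initial conditions, the optimal splittings at $t_0$ are among these. Hence \eqref{escape} still holds, with $u_0$ bounded away from zero. By Lemma~\ref{lem-escape}, all these solutions recede at a uniform rate as long as they are defined. So $\mathcal L\subseteq\mathcal W$.

Poisson stable points are not wandering, so $\vol(\mathcal W\setminus\mathcal L)=0$ by Theorem~\ref{th-main}. Since $\mathcal W$ is open, $\mathcal L$ is dense in it.
\end{proof}

\end{document}
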